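\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ac}{\operatorname{ac}}
\newcommand{\rv}{\operatorname{rv}}
\newcommand{\RV}{\mathrm{RV}}
\newcommand{\bK}{\mathbf K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\numberwithin{equation}{subsection}

\title[Ax--Kochen--Ershov for Mellin transforms]{An Ax--Kochen--Ershov principle for Mellin transforms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
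We prove an Ax--Kochen--Ershov principle for local fields together with their groups of characters. Take any statement built from bounded Fourier and Mellin integrals of definable data by continuous operations, suprema and averages, over points and over characters of arbitrary conductor. Up to an error tending to zero as the residue characteristic grows, its value depends only on the residue field, and all its quantifiers can be eliminated. We also show that identities between motivic Mellin functions transfer between local fields which only share their residue field, answering a question of Cluckers, Loeser, Nguyen and Vermeulen.
\end{abstract}
\maketitle

\section{Introduction}

By the theorem of Ax--Kochen and Ershov \cite{AK,Er}, a first order statement about valued fields holds in $\QQ_p$ if and only if it holds in $\FF_p(\!(t)\!)$, once $p$ is large. Many questions about a local field $K$ in number theory and representation theory are not of this kind. They concern the characters $\chi$ of $K^\times$ and Mellin transforms
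\[
\chi\longmapsto\int_K g(x)\chi(x)\,dx,
\]
such as root numbers and Igusa's zeta functions. Here the two fields look very different. For odd $p$ the group $1+p\ZZ_p$ is topologically cyclic, whereas $1+t\FF_p[[t]]$ is not even topologically finitely generated. The classical remedy \cite{De} is to bound the conductor and to replace $\QQ_p$ by a highly ramified extension.

For additive characters, Cluckers and Loeser \cite{CL2} proved that identities between definable exponential integrals depend only on the residue field, for large $p$. Cluckers, Gordon and Halupczok \cite{CGH1,CGH2} did the same for integrability and for bounds; see \cite{Cl} for a survey with applications. Cluckers, Loeser, Nguyen and Vermeulen \cite{CLNV} brought multiplicative characters into the theory. Their transfer principle \cite[Theorem 9.2.2]{CLNV} concerns identities, for characters of bounded conductor, and requires an isomorphism between correspondingly deep residue rings. In \cite[Section 9.3]{CLNV} they single out the problem of whether the residue field alone suffices.

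The goal of this paper is to prove a full Ax--Kochen--Ershov principle in which characters are variables. We allow arbitrarily nested suprema, infima and averages, over field elements and over characters, with no bound on conductors. Every resulting sentence has asymptotically the same value in any two local fields with the same residue field (Theorem \ref{thm:transfer}). Moreover, every formula is uniformly approximable by a finite sum of Mellin integrals (Theorem \ref{thm:qe}). Unlike an identity, which speaks about all characters at once, such statements can assert that a character with prescribed behaviour exists. In particular, an individual character of $\QQ_p^\times$ has a counterpart over $\FF_p(\!(t)\!)$ with almost the same Mellin transforms (Corollary \ref{cor:match}). We also answer the question of \cite{CLNV} in its original language (Theorem \ref{thm:identities}).

The model for these statements is Hrushovski's theorem on finite fields with an additive character \cite{Hr}, extended to a multiplicative character by Ludwig \cite{Lu}. We work relative to the residue field and do not use their results. Our starting point is Postnikov's formula \cite{Po}, which writes a character of $1+p\ZZ_p$ as $\psi(a\log u)$ and underlies the method of stationary phase modulo prime powers (see for instance \cite{Ke}). In characteristic $p$ only truncated logarithms exist, and they describe a character of large conductor on a tiny subgroup only. We show that a definable phase either oscillates or can be evaluated using truncated logarithms. The reason is the residue argument behind the theorems of Ostrowski and Ax on logarithmic differentials \cite{Os,Ax}, applied to coarsenings of the valuation.

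The paper is organized as follows. Section \ref{sec:results} contains the statements. Section \ref{sec:valued} prepares the valuation theory, and Section \ref{sec:phases} proves the dichotomy for phases just mentioned. Section \ref{sec:int} deduces that a Mellin integral is a sum of boundedly many character values. Section \ref{sec:match} constructs a back-and-forth system that respects characters. The main theorems are proved in Section \ref{sec:proofs}, which ends with the limitations of the method.

\section{Mellin functions on local fields}\label{sec:results}

\subsection{Notation and set-up}\label{subs:notation}
For each prime power $q$ fix a field $\FF_q$, a linear order on it, and a nontrivial additive character of it. A \emph{local field} is a non-archimedean local field $K$, of any characteristic, with valuation ring $\cO$ and maximal ideal $\cM$, equipped with
\begin{itemize}
\item a uniformizer $\varpi$ and an identification $\cO/\cM=\FF_q$;
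\item an additive character $\psi$ which is trivial on $\cM$ and induces the fixed character of $\FF_q$.
\end{itemize}
The residue characteristic is $p$, and $\cO$ has measure $1$. Put $\rv x=(\ac x,\ord x)$ for $x\ne0$ and $\rv0=0$. These lie in $\RV=(\FF_q^\times\times\ZZ)\cup\{0\}$, which depends only on $q$. \emph{Definable} means definable, uniformly in $K$, in the Denef--Pas language expanded by the order on the residue field. A \emph{residual map} is a definable map to some $\RV^r$.

Characters are continuous and unitary. The \emph{depth} $d(\chi)$ of a character $\chi$ of $K^\times$ is the least $d\ge0$ such that $\chi$ is trivial on $1+\cM^{d+1}$. Put $\rho(\chi)=d(\chi)$ if $d(\chi)>0$. Otherwise let $\rho(\chi)$ be the character of $\FF_q^\times\times\ZZ$ induced by $\chi$. For a tuple $\chi=(\chi_1,\dots,\chi_s)$ and $e\in\ZZ^s$ write
\[
\chi^e=\prod_i\chi_i^{e_i},\qquad |e|=\max_i|e_i|,\qquad \rho_n(\chi)=(\rho(\chi^e))_{|e|\le n}.
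\]

\subsection{Functions and formulas}
Families indexed by local fields need only be defined for large $p$.

\begin{defn}\label{def:mellin}
A \emph{Mellin function} of $x\in K^m$ and $\chi=(\chi_1,\dots,\chi_s)$ is a finite sum of families
\[
\int_{K^r}w_q\bigl(\tau(x,y),\rho_n(\chi)\bigr)\,\psi(g(x,y))\prod_{i=1}^s\chi_i(f_i(x,y))\,dy .
\]
Here $\tau$ is a residual map, $g$ and the $f_i$ are definable with values in $K$ and $K^\times$ respectively, and the \emph{weights} $w_q$ are arbitrary complex functions, one for each $q$. The integrals are required to converge absolutely. A Mellin function is \emph{bounded} if it is bounded uniformly in $K$, $x$ and $\chi$.
\end{defn}

This class contains the specializations of the motivic exponential functions of \cite{CL2} and their termwise absolutely convergent Fourier and Mellin transforms. Factors $|f|^z$ go into the weight. Bounded examples are $\psi(x)$, $\chi(x)$, indicator functions of definable conditions on $x$ and $d(\chi)$, and, for $d=d(\chi)>0$, the root number
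\[
q^{(1-d)/2}\int_{\ord y=-d}\chi(y)^{-1}\psi(y)\,dy .
\]
As the last example shows, boundedness may come from cancellation.

\begin{defn}\label{def:formula}
\emph{Mellin formulas} are the real-valued families $\Phi_K(x,\chi)$ obtained by the following rules.
\begin{itemize}
\item[(F1)] Take the real part of a bounded Mellin function.
\item[(F2)] Apply a continuous function to finitely many Mellin formulas.
\item[(F3)] Take the supremum or infimum over a field variable, or over a character variable.
\item[(F4)] Form $\int\Phi(x,y,\chi)\,w_q(\tau(x,y))\,dy$, where $\tau$ is residual, $w_q\ge0$, and $\int w_q(\tau(x,y))\,dy\le1$.
\item[(F5)] Average over $\chi_0$ in the compact group of characters of depth at most $\lambda(x)$, where $\lambda\ge0$ is definable.
\end{itemize}
In (F4) and (F5) we use upper integrals, so that measurability is not an issue. A \emph{Mellin sentence} is a Mellin formula without free variables.
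\end{defn}

Every additive character is $y\mapsto\psi(by)$ for some $b$, so quantifiers over additive characters are included.

\subsection{Results}

\begin{thm}[Transfer]\label{thm:transfer}
For every Mellin sentence $\Phi$ and every $\varepsilon>0$ there is $N$ such that
\[
|\Phi_K-\Phi_{K'}|<\varepsilon
\]
for all local fields $K,K'$ with the same residue field, of characteristic $p>N$.
\end{thm}

\begin{thm}[Quantifier elimination]\label{thm:qe}
For every Mellin formula $\Phi$ and every $\varepsilon>0$ there are a bounded Mellin function $F$ and an integer $N$ such that
\[
|\Phi_K(x,\chi)-F_K(x,\chi)|<\varepsilon
\]
for all $K$ with $p>N$, all $x$ and all $\chi$.
\end{thm}

\begin{cor}[Transfer of individual characters]\label{cor:match}
Fix Mellin formulas $\Phi_1,\dots,\Phi_r$, a residual map $\tau$, an integer $n$ and $\varepsilon>0$. Let $K,K'$ have the same residue field, with $p$ large in terms of these data. Then for every $(x,\chi)$ over $K$ there is $(x',\chi')$ over $K'$ with $\tau(x)=\tau(x')$, $\rho_n(\chi)=\rho_n(\chi')$ and
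\[
|\Phi_{j,K}(x,\chi)-\Phi_{j,K'}(x',\chi')|<\varepsilon\qquad(1\le j\le r).
\]
\end{cor}

\begin{rem}
The error term cannot be removed. For odd $p$, the sentence $\inf_x|1+\psi(x)|$ equals $0$ in $\QQ_p$ and $2\sin(\pi/2p)$ in $\FF_p(\!(t)\!)$. Boundedness in (F1) cannot be dropped either, since $\inf_x\min(1,q^2|1+\psi(x)|)$ equals $0$ in the first field and $1$ in the second.
\end{rem}

For identities no error occurs. The next statement uses the terminology of \cite{CLNV}, whose language $\mathcal L_D$ has residue rings and angular components of variable depths $\lambda$.

\begin{thm}[Transfer of identities]\label{thm:identities}
Let $X$ be an $\mathcal S_D$-definable set and $F_1,F_2\in\mathcal C_M^{\exp}(X)$. There is $N$ with the following property. Let $K,K'$ have the same residue field, of characteristic $p>N$, and fix any integer values of the constants $\lambda$. If $F_1=F_2$ at all enriched points over $K$ with these values, then the same holds over $K'$. Thus one can take $A'=0$ in \cite[Theorem 9.2.2]{CLNV}.
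\end{thm}

\section{Valued fields and definable objects}\label{sec:valued}

\subsection{Ultraproducts}
Consider two sequences of local fields $K_i,K_i'$ with the same residue fields $\FF_{q_i}$, where $p_i\to\infty$. Let $\bK,\bK'$ be their ultraproducts for a nonprincipal ultrafilter on $\mathbb N$. They are henselian of residue characteristic zero, and they have the same $\RV$.

Characters of these fields are understood to be internal. Integrals are computed coordinatewise, and $z\approx z'$ means that $z-z'$ is infinitesimal. By \emph{saturation} we mean that countably many internal sets with the finite intersection property have a common point. Integers and exponent vectors, such as $n$ and $e$ below, are always standard.

An \emph{embedding} is a field embedding of a countable subfield of $\bK$ into $\bK'$, or into $\bK$, which preserves $\rv$. A subfield $M\subset\bK$ is \emph{closed} if it is countable and relatively algebraically closed. It is then henselian. Write $\langle M,y\rangle$ for the closed subfield generated by $M$ and a tuple $y$. We use the following standard facts.

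\begin{itemize}
\item[(P1)] For large $p$, every first order formula is equivalent to one without field quantifiers, in which the field variables occur only through $\rv$ of finitely many polynomials over $\ZZ$. This is Pas's theorem \cite{Pas}, which is unaffected by extra structure on the residue field. Hence embeddings preserve all formulas with parameters in $\RV$. By saturation they extend to any countable overfield.

\item[(P2)] The elements of $\langle M,y\rangle$ are exactly the values $f(y)$ of $M$-definable functions. Such values are algebraic by (P1). Conversely, if a finite definable set has at least two elements and mean $m$, then $\rv(c-m)$ is not constant on it. Using the order on $\RV$ and induction, each of its elements is definable (compare \cite{CHR}).

\item[(P3)] For every residual map $\tau(x,y)$ there is a residual map $\tau'(x)$ such that, for large $p$, the measure of $\{y\mid\tau(x,y)=\xi\}$ depends only on $q$, $\tau'(x)$ and $\xi$. This follows from (P1) and the stability of constructible functions under integration \cite{Pas,CL1,CL2}.

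\item[(P4)] Let $M$ be closed. If an open or closed ball of $\bK^{\rm alg}$ centered in $\bK$ contains a root of a nonzero $P\in M[Z]$, then it meets $M$. Indeed, the mean of the roots of $P$ in the ball lies in the ball and is Galois invariant over $\bK$.

\item[(P5)] The extension $\langle M,y\rangle/M(y)$ is tame. It is an extension with ind-\'etale valuation ring, followed by a tower of totally ramified extensions $z^\ell=f$ of prime degree $\ell$.
\end{itemize}

\subsection{Generic elements}\label{subs:generic}
Let $M$ be closed. Call $w\in\bK$ \emph{generic} over $M$ if $\rv w\notin\rv M$. Factoring polynomials and using (P4), one gets
\begin{equation}\label{eq:gauss}
\ord\sum_jc_jw^j=\min_j\ord(c_jw^j)\qquad(c_j\in M).
\end{equation}
Fix such a $w$. Put $E=\langle M,w\rangle$ and $\partial=w\,d/dw$, an $M$-linear derivation of $E$.

\begin{lem}\label{lem:derivation}
For $f\in E$ one has $\ord\partial f\ge\ord f$, and there is $c\in M$ with $\ord(f-c)=\ord\partial f$.
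\end{lem}

\begin{proof}
The inequality holds on $M(w)$ by \eqref{eq:gauss}. It persists in the two kinds of extensions in (P5). In the first, $\partial$ preserves the valuation ring and the value group is unchanged. In the second, $\partial z/z=\partial f/(\ell f)$, and the nonzero terms of $\sum_{j<\ell}c_jz^j$ have distinct orders.

For the second claim let $f\notin M$. Suppose that $\ord(f-c)$ has no maximum for $c\in M$. Since $M$ is algebraically maximal, $M(f)/M$ is then immediate by \cite{Ka}. As $w$ is algebraic over $M(f)$, this contradicts \eqref{eq:gauss}. So choose $c$ attaining the maximum. Then $v=f-c$ is generic and $E=\langle M,v\rangle$. The first claim applies both to $\partial$ and to $\partial_v=v\,d/dv$. Since $(\partial v/v)(\partial_vw/w)=1$, both factors are units.
\end{proof}

\begin{lem}\label{lem:residues}
Let $\Delta$ be a convex subgroup of the value group of $E$. Let $b_1,\dots,b_r\in M$ satisfy $\min_j\ord b_j=0$, and let $g\in E$ and $u_j\in E^\times$ satisfy
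\[
\ord\Bigl(\partial g+\sum_jb_j\,\partial u_j/u_j\Bigr)>\Delta .
\]
Then $\ord\sum_jm_j\,\partial u_j/u_j>\Delta$ for some primitive $m\in\ZZ^r$.
\end{lem}

\begin{proof}
Bars denote residues for the valuation coarsened by $\Delta$. By Lemma \ref{lem:derivation}, $\partial$ induces a derivation $\bar\partial$ of $\bar E$ over $\bar M$, and we may assume $\ord g\ge0$. It suffices to find a nonzero $m$, since nonzero integers are units.

Suppose first that no nonzero multiple of $\ord w$ lies in $\ord M^\times+\Delta$. Then $\bar E/\bar M$ is algebraic, so $\bar\partial=0$. A power of each $u_j$ has the form $cw^kv$ with $c\in M$ and $\ord v\in\Delta$. So the residues of the $\partial u_j/u_j$ are rational numbers. They satisfy a nontrivial linear relation over $\bar M$, hence one over $\ZZ$.

Otherwise, raise the $u_j$ to a common power, scale $g$ accordingly, and multiply the $u_j$ by elements of $M$, so that $\ord u_j\in\Delta$. If $\bar\partial=0$, any $m$ works. If not, $\bar E$ has transcendence degree one over $\bar M$, and
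\[
d\bar g+\sum_j\bar b_j\,d\bar u_j/\bar u_j=0
\]
on a smooth projective curve over $\bar M^{\rm alg}$. Taking residues gives $\sum_j\bar b_j\operatorname{div}\bar u_j=0$. So the divisors satisfy a nontrivial relation $m$ over $\ZZ$. Then $\prod_j\bar u_j^{m_j}$ is algebraic over $\bar M$, and is killed by $\bar\partial$.
\end{proof}

\subsection{Functions on a ball}
For $M$ closed and $y\notin M$ put
\[
B_y=\{z\in\bK\mid\ord(z-y)>\ord(y-c)\text{ for all }c\in M\}.
\]
By (P4), for $z\in B_y$ the assignment $y\mapsto z$ is an embedding of $M(y)$. By (P1) and (P2) it extends to the embedding $f(y)\mapsto f(z)$ of $\langle M,y\rangle$. In particular, $M$-definable residual maps are constant on $B_y$.

\begin{lem}[Maximum principle]\label{lem:max}
Let $t\ne0$ satisfy $y+t\in B_y$, and put $M_1=\langle M,y,t\rangle$. Let $\eta\in\cO$ have residue transcendental over the residue field of $M_1$. Let $S$ be the $M_1$-algebra of functions on $\cO$ generated by the $z\mapsto f(y+tz)$ with $f$ definable over $M$. Then
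\[
\ord\phi(z)\ge\ord\phi(\eta)\qquad\text{for }\phi\in S\text{ and }z\in\{0,1\}.
\]
\end{lem}

\begin{proof}
Let $(\cO_1,\cM_1)$ be the valuation ring of $M_1$, which is nontrivial since $\ord t>\ord y$. Let $R$ be the henselization of $\cO_1[Z]$ along $\cM_1[Z]$. Every $z\in\cO$ gives an evaluation map $R\to\cO$.

By (P4), the substitution $y\mapsto y+tZ$ defines $T:M(y)\to R\otimes M_1$ with $T(f)\in f\cdot(1+\cM_1R)$. This map extends to $\langle M,y\rangle$ with the same property, by (P5). For the ind-\'etale part, lift the inclusion modulo $\cM_1R$. For $v^\ell=f$, put $T(v)=v\,(T(f)/f)^{1/\ell}$. Composing $T$ with evaluation at $z$ gives an embedding, which must send $f(y)$ to $f(y+tz)$. So every $\phi\in S$ comes from $R\otimes M_1$, and after scaling from $R$.

The localization of $R$ at $\cM_1R$ is ind-\'etale over the Gauss valuation ring. It is therefore a valuation ring with the value group of $M_1$, and its valuation is $\ord\phi(\eta)$. If $c\in\cO_1\setminus\{0\}$ and $\ord\phi(\eta)\ge\ord c$, then $v\phi\in cR$ for some $v\notin\cM_1R$. Now $R/\cM_1R$ is a domain, $R$ is ind-smooth over $\cO_1$, and $\cM_1R$ lies in the Jacobson radical. Hence $v$ is not a zero divisor on $R/cR$ \cite[11.3.7]{EGA}. So $\phi\in cR$ and $\ord\phi(z)\ge\ord c$. As $\phi(0),\phi(1)\in M_1$, the lemma follows.
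\end{proof}

\section{Phases in one variable}\label{sec:phases}

\subsection{Parameters of characters}
Put $G(K)=K\times(K^\times)^s$, with group law written multiplicatively. We combine $\psi$ and $\chi$ into the character
\[
\Xi(g,f)=\psi(g)\prod_i\chi_i(f_i)
\]
of $G(K)$. For $e\in\ZZ^s$ put $u^e=(u^{e_1},\dots,u^{e_s})$, so that $\Xi(0,u^e)=\chi^e(u)$. For $2\le n<p$ and $b\in K$ put
\begin{gather*}
L_n(u)=\sum_{0<j<n}(-1)^{j-1}(u-1)^j/j,\\
U_n(b)=\{u\in1+\cM\mid n\ord(u-1)+\ord b>0\}.
\end{gather*}
Then $u\mapsto bL_n(u)$ is a homomorphism from $U_n(b)$ to $K/\cM$.

Fix $a\in K^s$. Let $N_n\subset G(K)$ be generated by $\cM\times\{1\}$ and the elements
\[
\ell_n(e,u)=\bigl(-(e\cdot a)L_n(u),\,u^e\bigr),\qquad |e|\le n,\ u\in U_n(e\cdot a).
\]
Let $A_n$ be generated by $N_n$, by $\cO\times\{1\}$, and by the $(0,u^e)$ with $u\in K^\times$, $|e|\le n$ and $\ord(e\cdot a)\ge0$. One generator of each kind suffices for each $e$. So $N_n$ and $A_n$ are closed subgroups, definable uniformly in $a$, and they increase with $n$. In $\bK$ put $N_\infty=\bigcup_nN_n$ and $A_\infty=\bigcup_nA_n$.

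\begin{defn}
Call $a$ a \emph{parameter of level $n$} for $\chi$ if $\Xi$ is trivial on $N_n$, that is, if $\chi^e=\psi((e\cdot a)L_n)$ on $U_n(e\cdot a)$ for $|e|\le n$. Over $\bK$, a \emph{parameter} is a parameter of every level.
\end{defn}

If $a$ is a parameter of level $n$, then
\begin{equation}\label{eq:depth}
d(\chi^e)=\max(0,-\ord(e\cdot a))\qquad(|e|\le n).
\end{equation}

\begin{lem}\label{lem:exact}
There is a residual map $\kappa_n$ with the following property for large $p$. If $a$ is a parameter of level $n$ for $\chi$ and $\alpha\in A_n$, then $\Xi(\alpha)$ depends only on $q$, $\rho_n(\chi)$ and $\kappa_n(a,\alpha)$.
\end{lem}

\begin{proof}
Write $\alpha\in(g,\prod_eu_e^e)N_n$ as in the definition of $A_n$. Then $\Xi(\alpha)$ is determined by $\rho_n(\chi)$ and the tuple $(\rv g,(\rv u_e)_e)$. By (P1), the set of tuples which occur in this way depends only on a residual map of $(a,\alpha)$.
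\end{proof}

\subsection{The dichotomy}
Let $M$ be closed and $a\in M^s$. In the situation of Section \ref{subs:generic}, define a homomorphism $\theta:G(E)\to E$ by
\[
\theta(g,f)=\partial g+\sum_ia_i\,\partial f_i/f_i .
\]
It kills $G(M)$. By Lemma \ref{lem:derivation}, for $u\in E\cap U_n(e\cdot a)$,
\begin{equation}\label{eq:theta}
\theta(\ell_n(e,u))=(e\cdot a)(1-u)^{n-1}\,\partial u/u\in\cM .
\end{equation}

\begin{lem}\label{lem:reduce}
Let $h=(g,f)\in G(E)$ satisfy $\ord\theta(h)\ge0$. Then $h$ is a product of
\begin{itemize}
\item an element of $G(M)$;
\item an element $(\phi,1)$ with $\phi\in M[g,f_i^{\pm1}]$ and $\ord\phi\ge0$;
\item elements $\ell_n(e,u)$ with $u\in U_n(e\cdot a)$;
\item elements $(0,u^e)$ with $\ord(e\cdot a)\ge0$.
\end{itemize}
Each $u$ is a monomial in the $f_i$ with coefficient in $M^\times$. In particular $h\in G(M)A_\infty$.
\end{lem}

\begin{proof}
Write $f=\prod_{j=1}^ru_j^{e_j}$ with such monomials $u_j$, and use induction on $r$. With $b_j=e_j\cdot a$ one has $\theta(h)=\partial g+\sum_jb_j\partial u_j/u_j$. If all $b_j$ lie in $\cO$, then $\ord\partial g\ge0$. So $g\in M+\cO$ by Lemma \ref{lem:derivation}, and we are done.

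Otherwise we may assume that $\gamma=-\ord b_1$ is positive and maximal among the $-\ord b_j$. Let $\Delta$ be the largest convex subgroup not containing $\gamma$. Lemma \ref{lem:residues} applies to $\theta(h)/b_1$. After a change of the $u_j$ by an element of $\mathrm{GL}_r(\ZZ)$, and the dual change of the $e_j$, we thus have $\ord(\partial u_r/u_r)>\Delta$. We still have $\ord b_r\ge-\gamma$.

By Lemma \ref{lem:derivation}, $u_r=cu$ with $c\in M^\times$ and $\ord(u-1)>\Delta$. By the choice of $\Delta$, we have $n\ord(u-1)>\gamma$ for large $n$, so $u\in U_n(b_r)$. Dividing $h$ by $(0,c^{e_r})\,\ell_n(e_r,u)$ lowers $r$. It preserves the hypothesis by \eqref{eq:theta}.
\end{proof}

\begin{prop}\label{prop:dichotomy}
Let $y\notin M$ and let $h=(g,f):\bK\to G(\bK)$ be $M$-definable. Using the derivation $d/dy$ of $\langle M,y\rangle$, put
\[
b=\frac{dg(y)}{dy}+\sum_i\frac{a_i}{f_i(y)}\frac{df_i(y)}{dy}.
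\]
\begin{itemize}
\item[(i)] If $z,z'\in B_y$ and $b(z-z')\in\cO$, then
\begin{equation}\label{eq:linear}
h(z)/h(z')\in\bigl(b(z-z'),1\bigr)N_\infty .
\end{equation}
\item[(ii)] If $b(z-y)\in\cM$ for all $z\in B_y$, then $h(y)\in G(M)A_\infty$.
\end{itemize}
\end{prop}

\begin{proof}
(i) Replacing $y$ by $z'$ changes neither $B_y$ nor $\rv b$. So let $z'=y$ and $z=y+t$ with $t\ne0$. Take $M_1$, $\eta$ and $S$ as in Lemma \ref{lem:max}. Then $\eta$ is generic over $M_1$. For $\partial=\eta\,d/d\eta$ the chain rule gives
\[
\theta(h(y+t\eta))\equiv bt\eta\pmod\cM .
\]
Apply Lemma \ref{lem:reduce} over $M_1$. Each monomial $u$ in the resulting factorization lies in $M_1^\times(1+\cM)$. So the factors of the last kind can be absorbed in the others, and
\[
h(y+t\eta)=h_0\cdot(\phi(\eta),1)\prod_j\ell_n(e_j,u_j(\eta))
\]
with $h_0\in G(M_1)$, $\phi\in S$ and $u_j\in S^\times$. By \eqref{eq:theta} we have $\partial(\phi(\eta)-bt\eta)\in\cM$. By Lemma \ref{lem:derivation}, $\phi(\eta)-bt\eta-c\in\cM$ for some $c\in M_1$.

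By Lemma \ref{lem:max}, this congruence, the factorization, and the conditions $u_j(\eta)\in U_n(e_j\cdot a)$ all remain true when $\eta$ is replaced by $0$ or by $1$. Dividing the two resulting factorizations gives \eqref{eq:linear}.

(ii) Suppose that $\ord(y-c)$ has a maximum at $c\in M$. Then $w=y-c$ is generic and $B_y=y+w\cM$. Since $\cM=\varpi\cO$, the hypothesis says that $\theta(h(y))=wb$ lies in $\cO$, and Lemma \ref{lem:reduce} applies.

Suppose there is no maximum. By (i), $h(z)/h(y)\in N_\infty$ on $B_y$. By saturation this holds on a ball $\{z\mid\ord(z-y)>\ord(y-c)\}$ with $c\in M$. That ball contains some $c'\in M$, and $h(c')\in G(M)$.
\end{proof}

\section{Integration}\label{sec:int}

In this section, $M$ is closed, $a\in M^s$ is a parameter for $\chi$, and $\iota:M\to\bK'$ is an embedding. We use $\iota$ to read $M$-definable objects in $\bK'$. Call a character of $G(\bK)$ or of $G(\bK')$ \emph{$n$-admissible} if its additive component is as in Section \ref{subs:notation}, it is trivial on $N_n$, and its multiplicative components have the same $\rho_n$ as $\chi$.

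\subsection{Integration over one variable}

\begin{prop}\label{prop:int}
Let $\tau(x,y)$ and $h(x,y)$ be $M$-definable, with values in $\RV^r$ and in $G$, where $y$ is a single variable. Let $w$ be an internal function on $\RV^r$. Then there exist $n$, finitely many $M$-definable maps $h_j(x)$ to $G$, an $M$-definable residual map $\tau'(x)$ and internal functions $w_j$ such that
\begin{gather*}
\int w(\tau(x,y))\,\tilde\Xi(h(x,y))\,dy=\sum_jw_j(\tau'(x))\,\tilde\Xi(h_j(x)),\\
\sum_j|w_j(\tau'(x))|\le\int|w(\tau(x,y))|\,dy .
\end{gather*}
This holds in both $\bK$ and $\bK'$, for every $n$-admissible $\tilde\Xi$ and every $x$ for which the last integral converges.
\end{prop}

\begin{proof}
Fix $x$ and put $M_x=\langle M,x\rangle$. Call a ball $B=y+t\cO$ \emph{$n$-linear} if $\tau(x,\cdot)$ is constant on $B$ and there is $b$ such that \eqref{eq:linear} holds, with $N_n$ in place of $N_\infty$, for all $z,z'\in B$ with $b(z-z')\in\cO$. Call it \emph{$n$-null} if one can take $\ord(bt)\le0$. An $n$-null ball is a union of cosets of $b^{-1}\cO$, on each of which the integrand is a constant times a nontrivial additive character. So it contributes zero. On an $n$-linear ball which is not $n$-null, $h$ is constant modulo $N_n$.

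For a finite nonempty $C\subset M_x$, a \emph{$C$-ball} is a maximal ball disjoint from $C$. Consider the set of $y$ which lie in $C$ or in an $n$-linear $C$-ball. These countably many definable sets increase with $C$ and $n$. They cover $\bK$, by Proposition \ref{prop:dichotomy}(i) and saturation. Hence, for some $C$ and $n_0$, every $C$-ball is $n_0$-linear.

Let $y$ lie in a $C$-ball which is not $n_0$-null. We claim that $h(x,y)\in G(M_x)A_\infty$. This is clear if $y\in M_x$. Otherwise $\Xi\circ h$ is constant on $B_y$. By Proposition \ref{prop:dichotomy}(i), the hypothesis of part (ii) then holds, and the claim follows. By saturation there are $n\ge n_0$ and finitely many $h_j\in G(M_x)$ such that
\begin{itemize}
\item[$(*)$] every $C$-ball is $n_0$-null or is mapped by $h(x,\cdot)$ into $\bigcup_jh_jA_n$.
\end{itemize}

By (P2), the elements of $C$ and the $h_j$ are values at $x$ of $M$-definable functions. For given functions and given $n_0,n$, condition $(*)$ is a first order condition on $x$. By saturation finitely many choices cover all $x$, and we combine them by cases. By (P1) the same choices work in $\bK'$.

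Let $Y_j(x)$ be the set of $y$ in the remaining $C$-balls for which $j$ is the least index with $h(x,y)\in h_j(x)A_n$. The integral equals
\[
\sum_j\tilde\Xi(h_j(x))\int_{Y_j(x)}w(\tau(x,y))\,\tilde\Xi\bigl(h(x,y)/h_j(x)\bigr)\,dy .
\]
By Lemma \ref{lem:exact}, each integrand is a fixed internal function of a residual map. We conclude by (P3), setting $w_j=0$ where the integral diverges.
\end{proof}

\subsection{Mellin functions as finite sums}

\begin{cor}\label{cor:finite}
Let $F$ be a Mellin function and $x$ a tuple in $M$. There are $n$, finitely many $h_j\in G(M)$, and $c_j$ in the ultrapower of $\mathbb C$, such that
\[
F(x,\tilde\Xi)=\sum_jc_j\,\tilde\Xi(h_j)
\]
in both fields, for all $n$-admissible $\tilde\Xi$. If $F$ is bounded by $C$, one can take $|c_j|\le C$.
\end{cor}

\begin{proof}
The first claim follows from Fubini's theorem and repeated use of Proposition \ref{prop:int}, whose inequality preserves absolute convergence. If $h_i/h_j\in A_\infty$, increase $n$ and merge the two terms by Lemma \ref{lem:exact}. We may thus assume that $h_i/h_j\notin A_n$ for $i\ne j$.

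Since $A_n$ is closed, there is an internal open subgroup $V\supset A_n$ containing none of these quotients. For each $\omega$ in the internally compact annihilator of $V$, the character $\Xi\omega$ is $n$-admissible. The mean of $F(x,\Xi\omega)\,\omega(h_j)^{-1}$ over these $\omega$ is $c_j\Xi(h_j)$. So $|c_j|\le C$.
\end{proof}

\section{Back and forth}\label{sec:match}

\subsection{Matchings}

\begin{defn}
Let $\chi,\chi'$ be $s$-tuples of characters of $\bK^\times,\bK'^\times$, with associated characters $\Xi,\Xi'$. A \emph{matching} of $\chi$ with $\chi'$ is an embedding $\iota:M\to\bK'$ of a closed subfield such that
\begin{itemize}
\item some $a\in M^s$ is a parameter for $\chi$, and $\iota a$ is one for $\chi'$;
\item $\rho_n(\chi)=\rho_n(\chi')$ for all $n$;
\item $\Xi(h)\approx\Xi'(\iota h)$ for all $h\in G(M)$.
\end{itemize}
For $x$ in $M$ we say that $(x,\chi)$ and $(\iota x,\chi')$ are \emph{matched}.
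\end{defn}

The inverse of a matching is a matching. For $s=0$, any embedding of the relative algebraic closure of $\QQ$ is a matching, since this field is contained in $\cO$. We call it an \emph{initial matching}. To extend matchings we use a form of Weyl's criterion.

\begin{lem}\label{lem:weyl}
Let $\omega$ be a complex character of a countable abelian group $\Pi$, and let $\Pi_0$ be a subgroup. Let $Z$ be a countable intersection of internal sets. Let $z\mapsto\omega_z(h)$, for $h\in\Pi$, be internal functions of modulus one, multiplicative in $h$ for $z\in Z$.

Suppose that $\omega_z(h)\approx\omega(h)$ for $h\in\Pi_0$ and $z\in Z$. Suppose also that for any finitely many $h\notin\Pi_0$, some internal probability measure on an internal subset of $Z$ gives all of the functions $\omega_z(h)$ mean zero. Then there is $z\in Z$ with $\omega_z(h)\approx\omega(h)$ for all $h\in\Pi$.
\end{lem}

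\begin{proof}
Let $W$ be a neighbourhood of $\omega$ in the compact dual of $\Pi$. It meets the coset $\omega\Pi_0^\perp$ in a set of positive Haar measure. So some real trigonometric polynomial $P$ is negative outside $W$ and has positive mean on the coset. For a suitable measure as in the hypothesis, $P(\omega_z)$ has infinitesimally the same mean. Hence the standard part of some $\omega_z$ lies in $W$. Conclude by saturation.
\end{proof}

\subsection{Adding a point}

\begin{prop}\label{prop:point}
A matching $\iota$ on $M$ extends to a matching on $\langle M,y\rangle$, for every $y\in\bK$.
\end{prop}

\begin{proof}
Assume $y\notin M$, and extend $\iota$ to an embedding of $E=\langle M,y\rangle$, with $y\mapsto y'$. Every $z\in B_{y'}$ gives another extension $\iota_z$, with $y\mapsto z$. Put $\Pi=G(E)$ and $\omega_z=\Xi'\circ\iota_z$, and let $\omega$ be the standard part of $\Xi$ on $\Pi$.

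The quantity $b$ of Proposition \ref{prop:dichotomy} is a homomorphism $\Pi\to E$. Let $\Pi_0$ be the subgroup on which $b\cdot(B_y-y)\subset\cM$. By part (ii), $\Pi_0\subset G(M)A_\infty$. So $\omega_z\approx\omega$ on $\Pi_0$, by Lemma \ref{lem:exact}.

Given finitely many $h\notin\Pi_0$, choose a ball $y'+t\cO\subset B_{y'}$ with $\ord(\iota(b)t)\le0$ for all of them. By part (i), applied in $\bK'$, each $\omega_z(h)$ has mean zero on this ball. Now apply Lemma \ref{lem:weyl}.
\end{proof}

\subsection{Adding a character}

\begin{prop}\label{prop:character}
Let $\chi_0$ be a character of $\bK^\times$.
\begin{itemize}
\item[(i)] Every parameter $a$ for $\chi$ extends to a parameter for $(\chi_0,\chi)$.
\item[(ii)] Every matching of $\chi$ with $\chi'$ extends to a matching of $(\chi_0,\chi)$ with $(\chi_0',\chi')$, for some $\chi_0'$.
\end{itemize}
\end{prop}

\begin{proof}
(i) The depth is ultrametric, and is unchanged by taking nonzero powers. So it takes finitely many values on a finitely generated group. Choose $\nu=\chi_0^m\chi^e$ with $m\ge1$ of least depth $c$, and with $m$ least subject to this.

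If $c=0$, put $b=0$. If $c>0$, put $r=\lfloor c/n\rfloor+1$. Then $L_n$ induces an isomorphism
\[
(1+\cM^r)/(1+\cM^{c+1})\longrightarrow\cM^r/\cM^{c+1}.
\]
So $\nu=\psi(bL_n)$ on $U_n(b)=1+\cM^r$, for some $b$ of order $-c$. By saturation one $b$ works for all $n$.

We claim that, for $k\ne0$ and $e_1\in\ZZ^s$,
\begin{equation}\label{eq:independent}
\ord(kb+e_1\cdot a)=\min(\ord b,\ \ord(e_1\cdot a)).
\end{equation}
This is clear if $b=0$. If it failed for $c>0$, then $\nu^k\chi^{e_1}$ would have depth less than $c$. By \eqref{eq:independent}, $U_n(kb+e_1\cdot a)$ lies in $U_n(b)\cap U_n(e_1\cdot a)$. So $(b,a)$ is a parameter for $(\nu,\chi)$. The groups $U_n(\cdot)$ are $m$-divisible. Hence $((b-e\cdot a)/m,\ a)$ is a parameter for $(\chi_0,\chi)$.

(ii) By Proposition \ref{prop:point} we may assume $b\in M$. Define an open subgroup $V_n\subset\bK'^\times$ and a character $\nu_n'$ of it as follows. If $c>0$, let $V_n=U_n(\iota b)$ and $\nu'_n=\psi'(\iota b\,L_n)$. If $c=0$, let $V_n=\bK'^\times$, and let $\nu_n'$ be the character with $\rho(\nu'_n)=\rho(\nu)$. In both cases
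\[
(\nu_n'\chi'^{-e})(\iota u)\approx\chi_0(u^m)\qquad(u\in M^\times,\ \iota u\in V_n).
\]
The $m$-th roots of unity of $\bK'$ lie in $\iota M$. So $\nu_n'\chi'^{-e}$ is trivial on those in $V_n$, and
\[
\alpha_n(u^m)=(\nu_n'\chi'^{-e})(u)
\]
defines a character $\alpha_n$ of the open subgroup $W_n$ of $m$-th powers of elements of $V_n$. Since $\iota M$ is closed, $\alpha_n(\iota f)\approx\chi_0(f)$ whenever $f\in M^\times$ and $\iota f\in W_n$.

The extensions of $\alpha_n$ to $\bK'^\times$ form a coset of an internally compact group. Their mean value at any element outside $W_n$ is zero. By Lemma \ref{lem:weyl} with $\Pi=M^\times$, some extension $\chi_0'$ satisfies $\chi_0'(\iota f)\approx\chi_0(f)$ for all $f\in M^\times$. By saturation one $\chi_0'$ works for all $n$.

Now $\iota b$ is a parameter for $\chi_0'^m\chi'^e$, and $\iota$ preserves \eqref{eq:independent}. As in (i), the image under $\iota$ of the parameter for $(\chi_0,\chi)$ is therefore a parameter for $(\chi_0',\chi')$. In particular all depths agree, by \eqref{eq:depth}.

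It remains to compare monomials of depth zero. If $c>0$, they do not involve $\chi_0$. If $c=0$, they are generated by $\nu$ and by monomials of depth zero in $\chi$, because $m$ is minimal. In both cases $\rho$ agrees on them.
\end{proof}

\section{Quantifier elimination and transfer: proofs}\label{sec:proofs}

\subsection{Invariant families}
Call a bounded real family $\Phi_K(x,\chi)$ \emph{invariant} if $\Phi(x,\chi)\approx\Phi(x',\chi')$ for all pairs $\bK,\bK'$ as above and all matched tuples. Invariance is preserved by limits which are uniform for large $p$.

\begin{prop}\label{prop:approx}
Let $\Phi$ be invariant and $\varepsilon>0$. There is a bounded real Mellin function $F$ with $|\Phi-F|\le2\varepsilon$ for large $p$.
\end{prop}

\begin{proof}
Let $|\Phi|\le C$. We first claim that there are $n$, a number $\delta>0$, a residual map $\tau(x,a)$, and definable maps $h_1(x,a),\dots,h_J(x,a)$ to $G$ with the following property for large $p$. Let $(x,\chi,a)$ and $(x',\chi',a')$ be given over local fields with the same $q$, where $a,a'$ are parameters of level $n$. If they have the same data
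\[
D=(\tau(x,a),\rho_n(\chi)),
\]
and their points $\zeta=(\Xi(h_j(x,a)))_j$ in $(S^1)^J$ are within $\delta$, then their values of $\Phi$ are within $\varepsilon$.

Indeed, there are only countably many definable maps. If the claim failed, we could choose a sequence of counterexamples for longer and longer lists of them, with $n,p\to\infty$ and $\delta\to0$. By (P2) their ultraproduct would be a matching on $\langle\QQ,x,a\rangle$, contradicting invariance.

For given $q$ and $D$, define a function on $(S^1)^J$ by
\[
W_{q,D}(z)=\min\bigl(C,\ \inf\{\Phi_K(x,\chi)+2C\delta^{-1}\|z-\zeta\|\}\bigr),
\]
where the infimum is over all $(K,x,\chi,a)$ with these data. The $W_{q,D}$ are uniformly bounded and uniformly Lipschitz, and $|W_{q,D}(\zeta)-\Phi|\le\varepsilon$. Their Fej\'er means of a suitable fixed degree approximate them within $\varepsilon$. This gives a real finite sum
\[
T(x,a,\chi)=\sum_kw_{k,q}(\tau(x,a),\rho_n(\chi))\,\Xi(\tilde h_k(x,a)),
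\]
with bounded weights and definable $\tilde h_k$, such that $|T-\Phi|\le2\varepsilon$ whenever $a$ is a parameter of level $n$.

It remains to remove $a$. Put $d_e=d(\chi^e)$ and $r_e=\lfloor d_e/n\rfloor+1$. For large $p$ the set of parameters of level $n$ is nonempty, by Proposition \ref{prop:character}(i) and an ultraproduct argument. It is then a coset of the lattice
\[
\{\alpha\in K^s\mid\ord(e\cdot\alpha)>-r_e\text{ for }|e|\le n\}.
\]
By (P3), the measure $v$ of this lattice depends only on $q$ and the $d_e$. Let $P$ be the compact set of $a$ satisfying \eqref{eq:depth}. With normalized measures $du$, put
\begin{equation}\label{eq:F}
F=\frac1v\int_PT(x,a,\chi)\prod_{|e|\le n}\Bigl(\int_{U_n(e\cdot a)}\Xi(\ell_n(e,u))\,du\Bigr)\,da .
\end{equation}
By orthogonality, the product is $1$ if $a$ is a parameter of level $n$, and $0$ otherwise. So $F$ is the mean of $T$ over all such parameters. It is visibly a Mellin function.
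\end{proof}

\begin{prop}\label{prop:invariant}
Every Mellin formula is invariant.
\end{prop}

\begin{proof}
We follow Definition \ref{def:formula}. For (F1), Corollary \ref{cor:finite} writes the values at matched tuples as $\sum_jc_j\Xi(h_j)$ and $\sum_jc_j\Xi'(\iota h_j)$, with finitely many bounded $c_j$. These are infinitesimally close. Rule (F2) is clear. Rule (F3) follows from Propositions \ref{prop:point} and \ref{prop:character}, applied in both directions.

For (F4), replace $\Phi$ by the function $F$ of \eqref{eq:F}. The absolute integral in \eqref{eq:F} is bounded in terms of $q$ and $\chi$ alone. So the average of $F$ is a bounded Mellin function, hence invariant. It is within $2\varepsilon$ of the average of $\Phi$.

For (F5), write the variables as $(x,\chi_0,\chi)$. Matched tuples have the same $\lambda(x)$. If $\lambda(x)=0$, identify the characters of depth zero of the two fields through $\rho$. Adding such a pair to a matching gives a matching, with new parameter $0$. So the two integrands are infinitesimally close everywhere, and so are their averages.

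Now let $\lambda=\lambda(x)>0$. The restriction of $\chi_0$ to $1+\cM^\lambda$ is uniformly distributed among $q$ characters. Outside a set of $\chi_0$ of measure $O(1/q)$ we therefore have
\begin{equation}\label{eq:typical}
d(\chi_0^k\chi^e)=\max(\lambda,d(\chi^e))\qquad(0<|k|\le n,\ |e|\le n).
\end{equation}
In \eqref{eq:F}, replace each $\rho(\chi_0^k\chi^e)$ with $k\ne0$, as it occurs in $v$, $P$ and the weights of $T$, by the right hand side of \eqref{eq:typical}. The new function equals $F$ where \eqref{eq:typical} holds. It vanishes elsewhere, by \eqref{eq:depth}.

Its weights no longer involve $\chi_0$, and the mean of $\chi_0(f)$ is the indicator function of $f\in1+\cM^{\lambda+1}$. So its average over $\chi_0$ is a bounded Mellin function on the locus $\lambda>0$. This function is within $2\varepsilon+O(1/q)$ of the average of $\Phi$, which is therefore invariant.
\end{proof}

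\begin{proof}[Proof of Theorems \ref{thm:transfer} and \ref{thm:qe} and of Corollary \ref{cor:match}]
Theorem \ref{thm:qe} follows from Propositions \ref{prop:approx} and \ref{prop:invariant}. For the other two statements, take an ultraproduct of counterexamples with $p\to\infty$. By Propositions \ref{prop:point} and \ref{prop:character}, an initial matching extends so as to match the given tuple $(x,\chi)$, which is empty for a sentence, with some $(x',\chi')$. This contradicts Proposition \ref{prop:invariant}.
\end{proof}

\subsection{Transfer of identities}
In $\mathcal L_D$, the map $\ac_\lambda$ sends $x$ to the class of $x\varpi^{-\ord x}$ modulo $\cM^{\lambda+1}$. To treat all $\lambda$ at once, we add to our language the cross-section $\sigma(x)=\varpi^{\ord x}$, with $\sigma(0)=0$. Its model theory goes back to \cite{AK}; for integration with sections see \cite{Yin}. We need only the following.

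\begin{lem}\label{lem:section}
Let $\tau(x,y)$ be $\RV^r$-valued and definable using $\sigma$ and finitely many parameters from $\RV$. For every tuple $x$ in $\bK$ there is $x'$ in $\bK'$ such that the fibers of $\tau(x,\cdot)$ and $\tau(x',\cdot)$ over each point have equal measure.
\end{lem}

\begin{proof}
Consider embeddings of $\sigma$-stable subfields which commute with $\sigma$, for instance that of $\QQ$. Such an embedding of $M$ extends to any countable $\sigma$-stable $E\supset M$.

To see this, note that the ring generated over $M$ by $\sigma(E)$ consists of sums $\sum_jc_j\varpi^{\gamma_j}$, with the $\gamma_j$ distinct modulo $\ord M^\times$. The nonzero terms have distinct orders. So $\varpi^\gamma\mapsto\varpi'^\gamma$ defines an embedding of its fraction field. Any further extension to $E$ commutes with $\sigma$.

By back and forth, these embeddings preserve all formulas involving $\sigma$, with parameters in $\RV$. Let $x'$ be the image of $x$ under one of them. By saturation there are finitely many terms $t_j(x,y)$ in the ring operations and $\sigma$ such that $\tau$ is a function of the $\rv t_j$, the same function in both fields. We take this list closed under subterms.

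Fix the tuple $\gamma=(\ord t_j)_j$, with $\varpi^\infty=0$. Replacing each $\sigma(t_j)$ by $\varpi^{\gamma_j}$ turns the terms into polynomials $P_j(x,y,\varpi^\gamma)$. The set of $y$ with this value of $\gamma$ is defined by $\ord P_j=\gamma_j$ for all $j$. Our embedding extends so as to send $\varpi^\gamma$ to $\varpi'^\gamma$. So by (P3) this set makes the same contribution to each fiber in both fields. Now sum over $\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:identities}]
Write $F=F_1-F_2$ in terms of the generators of \cite{CLNV}, and extend it by zero outside $X$. Fix the $\lambda$, the uniformizers, the value group coordinates of the point, and nonzero values of modulus at most one for the variables $T_i$. Lift the residue ring coordinates to $\cO$.

A sum over a residue ring is a multiple of an integral over $\cO$. The arguments of the characters can be made into further integration variables. So $F$ is a finite sum of integrals, of bounded functions with bounded support, of the form
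\[
\int w(\tau(x,y))\,\psi(y_0)\prod_j\chi_{t_j}(y_j)\,dy,
\]
where $\tau$ is definable using $\sigma$, uniformly in the fixed integers.

As in \cite{CLNV}, let $\psi$ now range over all additive characters trivial on $\cM$ and not on $\cO$. Let $\chi_t$ range over the characters of $(\cO/\cM^{t+1})^\times$, extended by zero. Let $V(x)$ be the mean of $|F|^2$ over all these characters. Since $F$ is continuous in $\psi$, we have $V(x)=0$ if and only if $F$ vanishes at $x$ for all characters.

The mean of $\psi(z)$ depends only on $q$ and $\ord z$. The mean of $\chi_t(u)\overline{\chi_t(u')}$ is the indicator function of the condition that $u$ and $u'$ give the same unit modulo $\cM^{t+1}$. So $V(x)$ is a sum of integrals of the above form without characters. By Lemma \ref{lem:section} and an ultraproduct argument, $V$ takes the same set of values over $K$ and over $K'$ for large $p$, uniformly in everything we fixed.
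\end{proof}

\subsection{Some perspectives}
All our results require $p$ to be large. They say nothing about definable sets in $\FF_q(\!(t)\!)$ for a fixed small $p$. The proofs use compactness and give no rate of convergence in Theorem \ref{thm:transfer}.

Theorems \ref{thm:transfer} and \ref{thm:qe} are proved for Denef--Pas data. The cross-section implicit in $\mathcal L_D$ is allowed only in Theorem \ref{thm:identities}. With it, Corollary \ref{cor:finite} fails, as the sums $\sum_{0<j<\lambda}\psi(\varpi^{-j})$ show.

Finally, it would be desirable to treat characters of non-split tori. These are the characters relevant to the questions on Harish-Chandra characters raised in \cite[Section 9.3]{CLNV}.

\begin{thebibliography}{99}
\bibitem{Ax} J. Ax, \emph{On Schanuel's conjectures}, Ann. of Math. 93 (1971).
\bibitem{AK} J. Ax and S. Kochen, \emph{Diophantine problems over local fields} I, II, Amer. J. Math. 87 (1965); III, Ann. of Math. 83 (1966).
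\bibitem{Cl} R. Cluckers, \emph{From cell decomposition to motivic integration, Hensel minimality, and point counting}, arXiv:2610.09852.
\bibitem{CGH1} R. Cluckers, J. Gordon and I. Halupczok, \emph{Integrability of oscillatory functions on local fields: transfer principles}, Duke Math. J. 163 (2014).
\bibitem{CGH2} R. Cluckers, J. Gordon and I. Halupczok, \emph{Transfer principles for bounds of motivic exponential functions}, in: Families of automorphic forms and the trace formula, Springer, 2016.
\bibitem{CHR} R. Cluckers, I. Halupczok and S. Rideau-Kikuchi, \emph{Hensel minimality I}, Forum Math. Pi 10 (2022).
\bibitem{CL1} R. Cluckers and F. Loeser, \emph{Constructible motivic functions and motivic integration}, Invent. Math. 173 (2008).
\bibitem{CL2} R. Cluckers and F. Loeser, \emph{Constructible exponential functions, motivic Fourier transform and transfer principle}, Ann. of Math. 171 (2010).
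\bibitem{CLNV} R. Cluckers, F. Loeser, K. H. Nguyen and F. Vermeulen, \emph{Motivic Mellin transforms}, arXiv preprint, December 2024.
\bibitem{De} P. Deligne, \emph{Les corps locaux de caract\'eristique $p$, limites de corps locaux de caract\'eristique $0$}, in: Repr\'esentations des groupes r\'eductifs sur un corps local, Hermann, 1984.
\bibitem{Er} Yu. L. Ershov, \emph{On elementary theories of local fields}, Algebra i Logika 4 (1965).
\bibitem{EGA} A. Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique IV$_3$}, Publ. Math. IH\'ES 28 (1966).
\bibitem{Hr} E. Hrushovski, \emph{Ax's theorem with an additive character}, EMS Surv. Math. Sci. 8 (2021).
\bibitem{Ka} I. Kaplansky, \emph{Maximal fields with valuations}, Duke Math. J. 9 (1942).
\bibitem{Ke} D. Kelmer, \emph{Distribution of twisted Kloosterman sums modulo prime powers}, arXiv:0801.4162.
\bibitem{Lu} S. M. Ludwig, \emph{Pseudofinite fields with additive and multiplicative character}, preprint, 2025.
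\bibitem{Os} A. Ostrowski, \emph{Sur les relations alg\'ebriques entre les int\'egrales ind\'efinies}, Acta Math. 78 (1946).
\bibitem{Pas} J. Pas, \emph{Uniform $p$-adic cell decomposition and local zeta functions}, J. Reine Angew. Math. 399 (1989).
\bibitem{Po} A. G. Postnikov, \emph{On Dirichlet $L$-series with the character modulus equal to the power of a prime number}, J. Indian Math. Soc. 20 (1956).
\bibitem{Yin} Y. Yin, \emph{Integration in algebraically closed valued fields with sections}, Ann. Pure Appl. Logic 164 (2013).
\end{thebibliography}
\end{document}
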